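# Light-cone flux and scattering of rough solutions of the defocusing Klein–Gordon equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove scattering below the energy norm for the defocusing Klein–Gordon equation on $\mathbb R^3$ with power $3\le p<5$, for data of any size and with no symmetry. The regularity threshold is explicit and independent of the data. For $p=3$ the result holds for every $s>1/2$, which is the whole subcritical range. The same proof gives global well-posedness of the defocusing cubic wave equation for every $s>1/2$. The main tool is a weighted $L^2$ estimate that depends only on integrals of the weight over light cones.

## 1. Introduction

Consider real or complex solutions on $\mathbb R\times\mathbb R^3$ of
$$\partial_t^2U-\Delta U+\mu U+f(U)=0,\qquad f(U)=|U|^{p-1}U,\quad 3\le p<5,\tag{1.1}$$
where $\mu=1$ (Klein–Gordon) or $\mu=0$ (wave). Write
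$$\vec U=(U,\partial_tU),\qquad \mathcal H^s=H^s\times H^{s-1},\qquad s_c=\frac32-\frac2{p-1},\qquad \theta=\frac{1-s}{1-s_c}.$$
Thus $\theta=0$ is the energy space and $\theta=1$ is the scaling-critical regularity.

### Previous results

For $\mu=1$, scattering in $\mathcal H^1$ is due to Brenner [Br]; see also [GV]. Below the energy norm, the best large-data scattering results known to me are the following two, both for $3<p<5$.

* Kwon and Roy [KR] treat data of norm at most $A$ when $s>\tilde s(A,p)$. Their gap $1-\tilde s$ is the reciprocal of an exponential tower whose height is a power of $A$. So no fixed $s<1$ is covered for all data.
* Roy [R1] treats radial data when $\theta<\min\{\frac{p-3}{p-2},\frac{5-p}{6-p}\}$. This bound is at most $\frac12$.

Global existence alone was proved for $\mu=0$ and $\theta<\frac{5-p}{7-p}$ by Kenig, Ponce and Vega [KPV]; see also [GP, Sh]. Miao, Zhang and Fang [MZF] proved global existence below the energy norm for $\mu=1$. I know of no result for general data and $3<p<5$ that goes beyond $\theta=\frac12$.

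For the cubic wave equation, Roy [R2] reached $s>\frac{13}{18}$. For radial solutions of the wave equation, Dodson reached the critical regularity [D1, D2]. Su and Zhao [SZ] recently proved scattering for the cubic Schrödinger equation for $s>\frac12$. They list the corresponding global existence result for the non-radial cubic wave equation as expected, but do not prove it.

### New results

**Theorem 1.** Let $\mu=1$ and $s<1$. Assume that
$$p=3,\ \ s>\frac12,\qquad\text{or}\qquad 3<p<5,\ \ s>1-\frac{(5-p)(4p-1)}{2(4p^2-7p+27)}.$$
Then for every $A$ and all data with $\|\vec U(0)\|_{\mathcal H^s}\le A$, the solution of (1.1) is global and
$$\sup_{t\in\mathbb R}\|\vec U(t)\|_{\mathcal H^s}+\|U\|_{L^{2(p-1)}(\mathbb R^{1+3})}\le C(A,s,p).$$
Moreover, there are free Klein–Gordon solutions $U_\pm$ with $\|\vec U(t)-\vec U_\pm(t)\|_{\mathcal H^s}\to0$ as $t\to\pm\infty$.

For $3<p<5$ the condition reads $\theta<\frac{(p-1)(4p-1)}{4p^2-7p+27}$, and this bound always exceeds $\frac12$. So Theorem 1 removes the dependence on $A$ from the threshold in [KR]. It also improves the radial threshold of [R1] for every $p$.

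**Theorem 2.** Let $\mu\in\{0,1\}$ and $s<1$. Equation (1.1) is globally well-posed in $\mathcal H^s$ if $p=3$ and $s>\frac12$, or if $3<p<5$ and $\theta<\frac{4p-1}{4p+1}$.

Some values of the thresholds for $s$ are:

| $p$ | $s_c$ | radial scattering [R1] | Theorem 1 | Theorem 2 |
|---|---|---|---|---|
| 3 | 0.5 | not covered | 0.5 | 0.5 |
| 3.5 | 0.7 | 0.9 | 0.811 | 0.74 |
| 4 | 0.833 | 0.917 | 0.881 | 0.853 |
| 4.5 | 0.929 | 0.976 | 0.944 | 0.936 |

We do not treat $s=s_c$, and for $3<p<5$ a gap above $s_c$ remains. In the proof, that gap comes from the finite smoothness of $f$ at the origin.

### Method

The energy flux bounds the integral of $|U|^{p+1}$ over every light cone. We show that this bound makes $|U|^{p-1}$ a small potential for high-frequency waves, on time intervals of any length. The high-frequency estimate in turn shows that the energy and the flux of the low frequencies are almost conserved. For scattering we add an interaction Morawetz estimate, which gives polynomial bounds in place of the tower in [KR].

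Several ideas are borrowed. The almost conservation scheme is that of [CKSTT], and the recurrence in frequency follows the spirit of [D1, SZ]. Lemma 3.1 is a space-time relative of Kato-class estimates such as those in [RS]. Energy flux was used for random rough data in [Bg]. The interaction functional is of the type used in [PV]; see [D3] for another one adapted to waves. The final dispersive argument goes back to [MS].

## 2. Notation and standard facts

Put $q=2(p-1)$ and $z\cdot z'=\operatorname{Re}z\overline{z'}$. The norm $\|\cdot\|_a$ is the space-time $L^a$ norm on the time interval under discussion. Functions are extended by zero outside that interval.

The smooth radial multiplier $P_{\le M}$ equals $1$ for $|\xi|\le M$ and $0$ for $|\xi|\ge2M$. Put $P_1=P_{\le1}$, and $P_M=P_{\le M}-P_{\le M/2}$ for dyadic $M\ge2$. Write $u_M=P_Mu$. The letters $L,M,N$ denote dyadic numbers $\ge1$.

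We use the following standard facts; see [GV, KT, LS].

**(S1) Strichartz estimates.** Let $Y=L^{q_1}_tL^{r_1}_x$ with $q_1=\frac{2p}{1+s_c}$ and $r_1=\frac{2p}{2-s_c}$. If $(\partial_t^2-\Delta+1)z=G$, then
$$\|z\|_Y+\|z\|_{p+1}+\|\vec z\|_{L^\infty_t\mathcal H^{s_c}}\lesssim\|\vec z(t_0)\|_{\mathcal H^{s_c}}+\|G\|_{L_t^{q_1/p}L_x^{r_1/p}}.$$
For $G=-f(z)$ the last term is $\|z\|_Y^p$. So for solutions of (1.1) with $\mu=1$ and small $\mathcal H^{s_c}$ data, the left side is bounded by a constant times the norm of the data.

**(S2) Local theory.** For $s_c<s\le1$, equation (1.1) is locally well-posed in $\mathcal H^s$, with $U\in L^q_{t,x}$ and with an existence time depending only on the norm of the data. Solutions with $\mathcal H^1$ data are global, satisfy $f(U)\in L^1_{t,\rm loc}L^2_x$, and have finite speed of propagation.

**(S3) Persistence and scattering.** A bound on $\|U\|_q$ gives a bound on $\|\vec U\|_{L^\infty_t\mathcal H^s}$ in terms of the data. If $\mu=1$, this bound is independent of the length of the interval, and $U\in L^q(\mathbb R^{1+3})$ implies scattering in $\mathcal H^s$. These facts follow by subdividing time and using the $L^4$ Strichartz estimate with
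$$\|\langle\nabla\rangle^{s-1/2}f(U)\|_{4/3}\lesssim\|U\|_q^{p-1}\|\langle\nabla\rangle^{s-1/2}U\|_4 .$$

By approximation and time reversal, it therefore suffices to prove the following.

> **Goal.** If $\vec U(0)\in\mathcal H^1$ and $\|\vec U(0)\|_{\mathcal H^s}\le A$, then $\|U\|_{L^q([0,T]\times\mathbb R^3)}\le C(A,s,p)$. For Theorem 2 the constant may also depend on $T$.

## 3. A weighted estimate from light-cone integrals

For $1\le a<\infty$ define
$$\|h\|_{\mathcal C^a}^a=\operatorname*{ess\,sup}_{(t_0,x_0)}\sum_\pm\int_{\mathbb R^3}|h(t_0\pm|x-x_0|,x)|^a\,dx .$$
These norms are translation invariant, so convolution with a finite measure is bounded on them.

Fix $0\le m\le1$ and put $\omega=\sqrt{m^2-\Delta}$. For a set $\Omega$ and a weight $\rho\ge0$ put
$$\nu(\Omega)=\|1_\Omega\|_{\mathcal C^1},\qquad \gamma(\nu)=\nu^{1/4}+(m\nu)^{1/3},\qquad [\rho]=\sum_{h\in2^{\mathbb Z}}h\,\gamma\big(\nu\{\rho>h\}\big).$$
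Let $M\ge2$, and let $\psi$ range over a bounded subset of $C_c^\infty(\frac14,4)$. Define
$$\mathcal KG(t)=\int e^{\pm i(t-t')\omega}\psi(|\nabla|/M)G(t')\,dt',$$
where the integral is over $t'<t$ or over $t'>t$.

**Lemma 3.1.** Uniformly in $m$ and $M$,
$$\|\rho\,\mathcal K(\rho'G)\|_2\lesssim M^{1/2}[\rho][\rho']\|G\|_2 .$$

*Proof.* Let $K(t,x)$ be the kernel of $e^{\pm it\omega}\psi(|\nabla|/M)$. We claim that for $R\le|t|\le2R$,
$$|K(t,x)|\le\kappa_R(|t|-|x|),\qquad \int_{\mathbb R}\kappa_R\lesssim\frac MR\Big(1+\frac{m^2R}M\Big)^{1/2}.\tag{3.1}$$
By scaling it suffices to prove this with $M=1$. The case $R\le1$ is clear. Let $R\ge1$, $B=1+m^2R$ and $\sigma=|t|-|x|$.

The group velocity exceeds $\frac15$ on the support of $\psi$. Hence $|K|\lesssim R^{-10}$ for $|x|\le R/10$. For $|x|\ge R/10$ use
$$K(t,x)=\frac{C}{|x|}\int e^{\pm it\sqrt{m^2+r^2}}\sin(r|x|)\,r\psi(r)\,dr .$$
Van der Corput's lemma gives $|K|\lesssim R^{-1}B^{-1/2}$. If $|\sigma|\gg B$, the phases have first derivative at least $|\sigma|/2$ in modulus, and their higher derivatives are $O(B)$. Two integrations by parts then give $|K|\lesssim R^{-1}\sigma^{-2}$. So (3.1) holds with
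$$\kappa_R(\sigma)=CR^{-1}B^{-1/2}\langle\sigma/B\rangle^{-2}+CR^{-10}1_{|\sigma|\le2R}.$$
After undoing the scaling we also obtain the usual dispersive bound
$$|K(t,x)|\lesssim M^3\langle Mt\rangle^{-1}\langle m^2t/M\rangle^{-1/2}.\tag{3.2}$$

Let $\mathcal K_R$ be the part of $\mathcal K$ with $R\le|t-t'|<2R$. By unitarity its norm on $L^2_{t,x}$ is $O(R)$.

For fixed $(t,x)$, the level sets of $|t-t'|-|x-x'|$ lie on light cones. So the integral of $\kappa_R(|t-t'|-|x-x'|)$ over a set $\Omega'$ is $O(\nu(\Omega')\int\kappa_R)$. Put $\bar\nu=(\nu(\Omega)\nu(\Omega'))^{1/2}$. Schur's test and the unitarity bound give
$$\|1_\Omega\mathcal K1_{\Omega'}\|_{L^2\to L^2}\lesssim\sum_{R\in2^{\mathbb Z}}\min\Big\{R,\ \frac{\bar\nu M}R+\bar\nu m\sqrt{\frac MR}\Big\}\lesssim(\bar\nu M)^{1/2}+(m\bar\nu)^{2/3}M^{1/3}.$$
The last expression is at most $M^{1/2}\gamma(\nu(\Omega))\gamma(\nu(\Omega'))$. Now sum, using $\rho\lesssim\sum_hh1_{\rho>h}$ and the same bound for $\rho'$. ∎

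Let $\mathcal R_M$ be the set of weights satisfying $M^{1/4}[\rho]\le1$ or $M^{1/2}\|\rho\|_4\le1$. Define
$$\|z\|_{X_M}=\sup_{\rho\in\mathcal R_M}\|\rho z\|_2,\qquad \|G\|_{X_M'}=\sup_{\|z\|_{X_M}\le1}\iint|G||z| .$$
Both norms are monotone in the modulus and invariant under spatial translations. Also
$$\|z\|_4\le M^{1/2}\|z\|_{X_M},\qquad \|z\|_{X_M}\le\max\{1,L/M\}^{1/2}\|z\|_{X_L}.\tag{3.3}$$

**Corollary 3.2.** If $(\partial_t^2-\Delta+m^2)z=G\in L^1_tL^2_x$ on $[t_1,t_2]$ and $M\ge2$, then
$$\|(Mz_M,\partial_tz_M)\|_{L^\infty_tL^2_x\cap X_M}\lesssim\|(Mz_M,\partial_tz_M)(t_1)\|_{L^2_x}+\|G_M\|_{X'_M}.$$

*Proof.* We show that $\rho\mathcal K\rho'$ is uniformly bounded on $L^2$ for $\rho,\rho'\in\mathcal R_M$. For two weights of the first kind this is Lemma 3.1. For two of the second kind it is the Strichartz bound $\|\mathcal K\|_{L^{4/3}\to L^4}\lesssim M$, which follows from (3.2).

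By $TT^*$, the map $h\mapsto e^{\pm it\omega}\psi(|\nabla|/M)h$ is then bounded from $L^2_x$ to $X_M$. The mixed cases follow from the Christ–Kiselev lemma [CK], since $\frac43<2<4$.

By duality, $\mathcal K$ maps $X_M'$ to $X_M\cap L^\infty_tL^2_x$. Now apply Duhamel's formula, absorbing the symbols $(M/\omega)^{\pm1}$ into $\psi$. ∎

**Lemma 3.3.** Let $\lambda\ge2$, $m\lambda\le1$ and $H\ge1$. Suppose that $b\ge0$ satisfies $\|b\|_{\mathcal C^{p+1}}\le1$, $\|b\|_{\mathcal C^2}\le\lambda$ and $\|b\|_\infty\le H^{1/2}$. Then
$$[b^{(p-1)/2}]\lesssim H^{(p-3)/8}\log(\lambda H).$$

*Proof.* We must sum $h^{(p-1)/2}\gamma(\nu_h)$ over dyadic $h\le H^{1/2}$, where
$$\nu_h=\nu\{b>h\}\le\min\{h^{-p-1},\lambda^2h^{-2}\}.$$
First, $h^{(p-1)/2}\nu_h^{1/4}\le h^{(p-3)/4}\le H^{(p-3)/8}$.

Second, $h^{(p-1)/2}(m\nu_h)^{1/3}\le1$. For $h\ge1$ this follows from $\nu_h\le h^{-p-1}$ and $p<5$. For $h\le1$ it follows from $m\nu_h\le h^{-(p+3)/2}$ and $p\ge3$.

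These bounds handle the $O(\log(\lambda H))$ terms with $h\ge1/\lambda$. The remaining terms are $O((\lambda h)^{1/3})$, so their sum is $O(1)$. ∎

## 4. The bootstrap

Put $k=p$ if $p>3$. If $p=3$, let $k\ge3$ be as large as needed below. Put $\beta=2+6(1-s_c)$ for Theorem 1 and $\beta=1$ for Theorem 2. The hypothesis on $s$ in each theorem gives $s>s_c$ and $\beta\frac{1-s}{s-s_c}<2k-\frac12$.

Let $\delta_0=\frac{5-p}4$, and note that $1-s<\delta_0\le\frac12$. Fix $\delta\in(0,\delta_0]$ such that
$$\beta\,\frac{1-s}{s-s_c}\le2k-\frac12-4\delta.\tag{4.1}$$

Let $N$ be large, and define $\lambda$ by $\lambda^{s-s_c}=N^{1-s}$. Implicit constants may now depend on $A,s,p,k,\delta$, and in Theorem 2 also on $T$. They never depend on $N$. The symbol $\lessapprox$ allows in addition a fixed power of $\log N$.

Rescale by setting
$$u(t,x)=\lambda^{-2/(p-1)}U(t/\lambda,x/\lambda),\qquad m=\mu/\lambda,\qquad v=P_{\le N}u,\qquad w=u-v .$$
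Then $(\partial_t^2-\Delta+m^2)u+f(u)=0$, and
$$(\partial_t^2-\Delta+m^2)v+f(v)=g,\qquad g=f(v)-P_{\le N}f(u).$$
Define
$$W=\frac{m^2|v|^2}2+\frac{|v|^{p+1}}{p+1},\qquad e=\frac{|v_t|^2+|\nabla v|^2}2+W,\qquad\mathcal E(t)=\int e\,dx,$$
$$\Pi(J)=\int_J\int|u|^{p+1}\,dx\,dt,\qquad d_M=\max\{1,M/N\}^{1-s}.$$

The rescaled data satisfy
$$\|(\lambda^{-2}-\Delta)^{s/2}u(0)\|_{L^2}+\|(\lambda^{-2}-\Delta)^{(s-1)/2}u_t(0)\|_{L^2}\lesssim N^{s-1},\qquad\|u(0)\|_{\dot H^{s_c}}\lesssim1 .$$
Since $\dot H^{s_c}\cap\dot H^1\subset L^{p+1}$, we get $\mathcal E(0)\le E_0$ with $E_0$ independent of $N$. We also get $\|v(0)\|_{L^2}\lesssim\lambda$ and, for $t_1=0$,
$$\|(Mu_M,\partial_tu_M)(t_1)\|_{L^2}\lesssim d_M\qquad(M\ge2).\tag{4.2}$$

Let $I=[0,\lambda T']$ with $T'\le T$. Let $K_0=C_p(E_0+1)$, with $C_p$ large. We assume the following bounds on $I$:
$$\sup_I\mathcal E+\|W\|_{\mathcal C^1}\le K_0,\tag{B1}$$
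$$\Big(\sum_{M\ge N}\|u_M\|_q\Big)^{p-1}\le N^{-\delta_0},\tag{B2}$$
$$\Pi(I)\le N^{2k-\frac12-2\delta}.\tag{B3}$$
We will show that, for large $N$, each bound then holds with half its right side.

The left sides are continuous in $T'$. For (B2), this is because $u$ has finite energy, so the series converges uniformly. For (B1), it follows from the trace inequality
$$\int_{|x-x_0|=r}|h|\,dS\le\|\nabla h\|_{L^1}.$$
The bounds hold for small $T'$. So once they are improved, they hold for $T'=T$.

Under (B1) we have $\|v\|_{\mathcal C^2}\lesssim\lambda$. This is immediate if $\mu=1$. If $\mu=0$, it follows from the trace inequality together with $|I|\lesssim\lambda$ and $\|v(t)\|_{L^2}\lesssim\lambda$.

For $1\le H\le N$, call $b\ge0$ an *$H$-coefficient* if $b\le b'+b''$ with $b',b''\ge0$ and
$$\|b'\|_{\mathcal C^{p+1}}+\lambda^{-1}\|b'\|_{\mathcal C^2}+H^{-1/2}\|b'\|_\infty\lessapprox1,\qquad\|b''\|_q^{p-1}\lesssim N^{-\delta_0}.$$
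Write each of $(b')^{p-1}$ and $(b'')^{p-1}$ as the square of a weight. Lemma 3.3 and Cauchy–Schwarz give
$$\|b^{p-1}z\|_{X_M'}\lessapprox\Big((ML)^{1/4}H^{(p-3)/4}+(ML)^{1/2}N^{-\delta_0}\Big)\|z\|_{X_L}.\tag{4.3}$$
The second term is absent if $b''=0$.

Finally, let $\phi_L(x)=L^3\langle Lx\rangle^{-4}$ and put
$$c_L=\phi_L*|u_L|,\qquad b_L=\sum_{L'\le L}c_{L'},\qquad G_L=b_L^{p-1}c_L .$$
For $L<N$ we have $u_L=P_Lv$. Bernstein's inequality and $\|v(t)\|_{L^6}\lesssim1$ then give $\|c_L\|_\infty\lesssim L^{1/2}$. So by (B1) and (B2), $b_L$ is a $\min\{L,N\}$-coefficient for every $L\le\infty$. If $L<N$ we may take $b''=0$.

## 5. High frequencies

**Lemma 5.1.** If $M'\le M$ and $M\ge2$, then pointwise
$$|P_Mf(P_{\le M'}u)|\lesssim\sum_{L\le M'}(L/M)^kG_L .$$

*Proof.* Fix $(t,x)$. Put $h=P_{\le M'}u$ and $\eta(y)=h(x+y)-h(x)$. All sums below are over $L\le M'$. Frequency localization gives
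$$|\nabla^ju_L(x+y)|\lesssim L^j\langle Ly\rangle^4c_L(x).$$
Let $n=3$ if $p\le4$, and $n=4$ otherwise. Taylor's formula on $\mathbb C=\mathbb R^2$ gives
$$f(h(x+y))=\sum_{i=0}^n\frac1{i!}f^{(i)}(h(x))[\eta(y)^{\otimes i}]+O(|\eta(y)|^p).$$
The remainder vanishes if $p=3$. We integrate this identity against the kernel of $P_M$.

For the remainder, $|\eta(y)|\lesssim\langle My\rangle^5M^{-1}\sum Lc_L$, and
$$\Big(\sum_LLc_L\Big)^p\le p\sum_LLc_L\Big(\sum_{L'\le L}L'c_{L'}\Big)^{p-1}\le p\sum_LL^pG_L .$$

The term $i=0$ integrates to zero. For $i\ge1$, choose an integer $j$ with $2j\ge k$. The kernel of $P_M$ is $M^{-2j}\Delta^j$ applied to an $L^1$-normalized Schwartz kernel at scale $1/M$. Integrate by parts. Bounding each derivative by the largest frequency present gives
$$|\nabla_y^{2j}\eta^{\otimes i}|\lesssim\langle My\rangle^Cb_{M'}^{i-1}\sum_LL^{2j}c_L .$$
Since $|f^{(i)}(h(x))|\lesssim b_{M'}^{p-i}$, these terms contribute $O\big(b_{M'}^{p-1}\sum_L(L/M)^kc_L\big)$.

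Telescope $b_{M'}^{p-1}-b_L^{p-1}$, and use $c_L\le b_{L'}$ for $L'\ge L$. This gives
$$b_{M'}^{p-1}c_L\lesssim\sum_{L\le L'\le M'}G_{L'} .$$
Summing in $L$ finishes the proof. ∎

For $J=[t_1,t_2]\subset I$, let $a_M(J)$ be the norm of $(Mu_M,\partial_tu_M)$ in $L^\infty_tL^2_x\cap X_M$ on $J$.

**Proposition 5.2.** There are $M_0,\Lambda\lessapprox1$ such that, if (4.2) holds at $t_1$, then
$$a_M(J)\lesssim\tilde d_M:=d_M+\Lambda\,\Pi(J)^{1/2}M^{\frac14-k}\qquad\text{for all }M>M_0 .$$

*Proof.* We have $|f(P_{\le L}u)-f(P_{\le L/2}u)|\lesssim G_L$. Together with Lemma 5.1 and Corollary 3.2, this gives
$$a_M\lesssim d_M+\sum_L\min\{1,L/M\}^k\|G_L\|_{X_M'}.\tag{5.1}$$
For $L\ge2$ we have $\|c_L\|_{X_L}\lesssim a_L/L$. So (4.3) gives
$$\|G_L\|_{X_M'}\lessapprox\Big((M/L)^{1/4}L^{-\delta_0}+1_{L\ge N}(M/L)^{1/2}N^{-\delta_0}\Big)a_L.\tag{5.2}$$
Choose a dyadic $M_0\lessapprox1$ so that $M_0^{\delta_0}$ is much larger than the logarithmic factor in (5.2).

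For $L\le M_0$, use $G_L\le b_L^{(p-1)/2}b_L^{(p+1)/2}$. Lemma 3.3 gives
$$\|G_L\|_{X'_M}\lesssim M^{1/4}[b_L^{(p-1)/2}]\,\|b_L\|_{p+1}^{(p+1)/2}\lessapprox M^{1/4}\Pi(J)^{1/2}.\tag{5.3}$$
So for a suitable $\Lambda\lessapprox1$, these terms contribute $O(\tilde d_M)$ to (5.1).

Let $\alpha=\sup_{M>M_0}a_M/\tilde d_M$. It is finite, by the homogeneous estimate in Corollary 3.2 and Minkowski's inequality, since $u$ has finite energy and $f(u)\in L^1_tL^2_x$.

The sequence $L^{k-1/4}\tilde d_L$ is nondecreasing, and $L^{s-1}\tilde d_L$ is nonincreasing. By (B3), $\tilde d_L\sim d_L$ for $L\ge N/4$. Insert (5.2) into (5.1) and use these facts. For $L>M$ use also $1-s<\delta_0\le\frac12$. The terms with $L>M_0$ then contribute at most
$$C(\log N)^C(M_0^{-\delta_0}+N^{-\delta_0})\,\alpha\,\tilde d_M ,$$
where the logarithmic factor is the one in (5.2). Hence $\alpha\le C+\alpha/2$. ∎

We record some consequences. Taking $J=I$ gives
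$$a_M(I)\lesssim d_M\qquad(M\ge N/4).\tag{5.4}$$
Together with (B1), this shows that (4.2) holds at every $t_1\in I$.

By (3.3), Bernstein's inequality and interpolation, $\|u_M\|_4\lesssim M^{-1/2}a_M$ and $\|u_M\|_q\lesssim M^{s_c-1}a_M$. Since $4\le p+1\le q$, it follows that
$$\sum_{M\ge N}\|u_M\|_q\lesssim N^{s_c-1},\qquad\|w\|_{p+1}\lesssim1.\tag{5.5}$$
As $(p-1)(1-s_c)=2\delta_0$, **this improves (B2).**

Suppose that $\Pi(J)\le1$. Proposition 5.2 gives $\|P_{>M_0}u\|_q\lessapprox1$ on $J$. Interpolation between $L^{p+1}$ and $L^\infty$ gives the same bound for $P_{\le M_0}u$. Subdividing a general interval $J\subset I$, we obtain
$$\int_J\int|u|^q\lessapprox1+\Pi(J).\tag{5.6}$$
The $L^q$ norm is scale invariant. So (5.6) and (B3) will prove the Goal once the bootstrap is closed.

Finally, put $\Sigma=\sum_{L\le N}(L/N)^kG_L$. By (5.2), (5.3), Proposition 5.2 and (B3),
$$\|\Sigma\|_{X_N'}\lessapprox\Pi(I)^{1/2}N^{\frac14-k}+N^{-\delta_0}\lesssim N^{-\delta}.\tag{5.7}$$

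## 6. Almost conservation of energy and flux

**Proposition 6.1.** Let $J\subset I$ be an interval. Let $Z(t,x)$ be real, with $|Z|\le1$, $|\partial_tZ|\le N$, and spatial Fourier support in $|\xi|\le N/8$. Let $D$ be $\partial_t$, $\partial_{x_j}$, or multiplication by $N$. Then
$$\Big|\int_J\int Z\,g\cdot Dv\Big|\lessapprox N^{-\delta}.$$

*Proof.* Put $\ell=P_{\le N/8}u$, $b=b_\infty$ and $c=\sum_{L\ge N/4}c_L$. Then $|u|+|v|+|\ell|\lesssim b$ and $|w|+|v-\ell|\lesssim c$. By (3.3), (5.4) and $s>\frac12$, we have $\|c\|_{X_N}\lesssim N^{-1}$. So for every $N$-coefficient $\tilde b$, (4.3) gives
$$\|\tilde b^{p-1}c\|_{X_N'}\lessapprox N^{-\delta_0},\qquad\iint\tilde b^{p-1}c^2\lessapprox N^{-1-\delta_0}.\tag{6.1}$$

*Step 1: the contribution of $D(v-\ell)$.* Write $g=P_{>N}f(v)+P_{\le N}(f(v)-f(u))$. By Lemma 5.1, $|P_{>N}f(v)|\lesssim\Sigma$. Also $|f(v)-f(u)|\lesssim b^{p-1}c$. Hence $\|g\|_{X_N'}\lessapprox N^{-\delta}$, by (5.7) and (6.1). Since $\|D(v-\ell)\|_{X_N}\lesssim1$ by (5.4), this contribution is acceptable.

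It remains to treat $D\ell$. Since $P_{\le N}(ZD\ell)=ZD\ell$, we may replace $g$ by
$$f(v)-f(u)=-f'(\ell)w+O(b^{p-2}c^2).$$

*Step 2: the quadratic term.* By (6.1), it suffices to show that $|D\ell|/N$ is an $N$-coefficient. This is clear unless $D=\partial_t$.

If $|I|\le2/N$, Bernstein's inequality gives $\|\ell_t/N\|_q\lesssim N^{s_c-1}$, which is enough. Otherwise, for each $t\in I$ one of the times $t\pm1/N$ lies in $I$. Taylor's formula then gives
$$\frac{|\ell_t(t)|}N\le|\ell(t)|+\sum_\pm|\ell(t\pm\tfrac1N)|+\frac1N\int_{t'\in I,\ |t'-t|\le1/N}|\ell_{tt}(t')|\,dt'.$$
The equation and the bound $\|v\|_\infty^{p-1}\lesssim N^2$ give
$$|\ell_{tt}|\lesssim N^2\phi_N*|v|+\phi_N*|w|^p .$$
So $|\ell_t|/N$ is bounded by the sum of two functions. The first is the space-time convolution of $|v|$ with a measure of mass $O(1)$, and it serves as $b'$. The second is the convolution of $|w|^p$ with $CN^{-1}1_{|t|\le1/N}\phi_N$. This kernel has $L^2$ norm $O(1)$. By Young's inequality the second function has $L^q$ norm $O(\|w\|_q^p)$, so it serves as $b''$.

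*Step 3: the linear term.* The matrix $f'(\ell)$ is symmetric. So $f'(\ell)w\cdot D\ell$ equals $w\cdot Df(\ell)$, multiplied by $p$ in the case $D=N$.

Write $w=\sum_{L\ge2N}u_L$. The Fourier support of $Zu_L$ lies in $|\xi|>L/4$. In the $L$-th term we may therefore replace $f(\ell)$ by $\varphi_L=P_{>L/8}f(\ell)$. By Lemma 5.1 and (B1),
$$|\varphi_L|\lesssim(N/L)^k\Sigma,\qquad\|\varphi_L(t)\|_{L^2}\lesssim L^{-1}\|\nabla f(\ell(t))\|_{L^2}\lesssim L^{-1}N^{(p-1)/2}.$$
Move $D$ onto $Zu_L$. Bernstein's inequality gives $|\nabla Z|\lesssim N$, so $\|D(Zu_L)\|_{X_N}\lesssim(L/N)^{1/2}d_L$. Including the boundary terms in time, the total is at most a constant times
$$\sum_{L\ge2N}\Big((L/N)^{\frac12-k}d_L\|\Sigma\|_{X_N'}+d_LL^{-2}N^{(p-1)/2}\Big)\lessapprox N^{-\delta}.\qquad∎$$

**Improvement of (B1).** Put $j=-v_t\cdot\nabla v$. Then
$$\partial_te+\operatorname{div}j=g\cdot v_t,\qquad e-|j|\ge W .$$
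Proposition 6.1 with $Z=1$ gives $\sup_I\mathcal E\le E_0+1$.

Choose an even Schwartz function $\chi\ge0$ with integral one and Fourier support in $|\xi|\le\frac18$. Put $\chi_N=N^3\chi(N\cdot)$ and
$$Z=\chi_N*1_{\{|x-x_0|\le|t-t_0|\}} .$$
Then $|\partial_tZ|\lesssim N$. For $\pm(t-t_0)>0$, the local energy identity gives
$$\pm\Big(\frac d{dt}\int Ze\,dx-\int Zg\cdot v_t\,dx\Big)\ge\int_{|x-x_0|=|t-t_0|}\chi_N*W\,dS .$$
Integrate over the parts of $I$ on either side of $t_0$, and apply Proposition 6.1. This gives $\|\chi_N*W\|_{\mathcal C^1}\le2E_0+3$.

Since $|v|\lesssim\phi_N*|v|$ and $\phi_N\lesssim\phi_N*\chi_N$, Jensen's inequality gives $W\lesssim\phi_N*\chi_N*W$. The constant here depends only on $p$. So (B1) improves if $C_p$ was chosen large enough.

**Proof of Theorem 2.** By (B1) and (5.5), $\Pi(I)\lesssim|I|+1\lesssim\lambda$. By (4.1) with $\beta=1$, this improves (B3) for large $N$. The bootstrap closes, and (5.6) proves the Goal. ∎

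## 7. Long times: proof of Theorem 1

Let $\mu=1$. It remains to improve (B3) with constants independent of $T$. We return to the original variables on $[0,T']$ and put
$$E=\lambda^{2(1-s_c)}\in[1,\lambda],\qquad N'=\lambda N,\qquad V=P_{\le N'}U,\qquad S(t)=\int|U(t,x)|^q\,dx .$$
From now on $W,e,j,g$ are formed from $V$ and $U$, with mass $1$ and cutoff $N'$.

Rescaling (B1), (5.4), (5.5) and (5.6) gives
$$\int e\,dx\lesssim E,\qquad\|\vec U-\vec V\|_{L^\infty_t\mathcal H^{s_c}}\lesssim N^{s_c-1},\qquad\|U-V\|_{p+1}\lesssim1,\tag{7.1}$$
$$\int_JS\lessapprox1+\frac\lambda E\int_J\int|U|^{p+1}.\tag{7.2}$$
Rescaling Proposition 6.1 gives
$$\Big|\int_J\int Z\,g\cdot DV\Big|\lesssim E\qquad\text{for }D\in\{\partial_t,\partial_{x_j},1\},\tag{7.3}$$
whenever $|Z|+|\partial_tZ|\lesssim1$ and $Z$ has spatial Fourier support in $|\xi|\le1$.

### 7.1. An interaction estimate

**Lemma 7.1.** Let $R\ge1$, and let $J\subset[0,T']$ be an interval with $|J|\ge10R$. Remove a piece of length $2R$ from each end of $J$, and call the result $J^\circ$. Let $J_i\subset J^\circ$ be disjoint intervals of length $R$. Then
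$$\sum_i\int_{J_i}\int_{J_i}\iint_{|x-y|\le50R}e(t',x)\,|V(t'',y)|^{p+1}\,dx\,dy\,dt'dt''\lesssim E^2\Big(R^2+\frac{|J|}R\Big).$$

*Proof.* Choose a real Schwartz function $\Psi(t,r)$ that is supported in $|t|\le2$ and does not vanish on $[-1,1]\times[-100,100]$. Require also that its Fourier transform in $r$ be supported in $[-\frac12,\frac12]$. Put $\Phi(t,r)=R^{-2}\Psi(t/R,r/R)^2$. For a unit vector $n$ and $t\in J^\circ$, define
$$\bar h(t,r)=\iint\Phi(t-t',r-x\cdot n)\,h(t',x)\,dx\,dt'.$$

Put
$$\mathcal L=\tfrac12(|V_t|^2-|\nabla V|^2)-W,\qquad j_n=j\cdot n,\qquad \tau=|\partial_nV|^2+\mathcal L .$$
Then $e=|V_t|^2-\mathcal L$. The equation for $V$ gives
$$\partial_t\bar e+\partial_r\bar j_n=\overline{g\cdot V_t},\qquad\partial_t\bar j_n+\partial_r\bar\tau=-\overline{g\cdot\partial_nV},\tag{7.4}$$
$$\mathcal L=\frac14(\partial_t^2-\Delta)|V|^2+\frac{p-1}{2(p+1)}|V|^{p+1}-\frac12g\cdot V.\tag{7.5}$$
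If $h(t,r)$ is real and $|h|\lesssim E$, then
$$\int_{J^\circ}\int h\ \overline{g\cdot DV}\,dr\,dt=O(E^2).\tag{7.6}$$
Indeed, by Fubini's theorem the left side equals $E\int_J\int Zg\cdot DV$ for some $Z$ admissible in (7.3).

Consider the functional
$$\mathcal M(t)=\iint\operatorname{sgn}(r-r')\,\bar j_n(t,r)\,\bar e(t,r')\,dr\,dr'.$$
It satisfies $|\mathcal M|\lesssim E^2$. By (7.4), $\mathcal M'$ equals $2\int(\bar e\bar\tau-\bar j_n^2)\,dr$ plus two terms of the type in (7.6). Hence
$$\int_{J^\circ}\int(\bar e\bar\tau-\bar j_n^2)\,dr\,dt\lesssim E^2.\tag{7.7}$$

We may assume $\bar e>0$. Otherwise, add $\varepsilon\exp(-r^2)$ to $\bar e$ throughout and let $\varepsilon\to0$ at the end. Put $a=\bar j_n/\bar e\in[-1,1]$ and $\zeta=(1-a^2)\bar e$. Then
$$\bar e\bar\tau-\bar j_n^2=\bar e\,(\bar\tau-2a\bar j_n+a^2\bar e)\ge\zeta\bar{\mathcal L}.\tag{7.8}$$
The inequality holds because, for every constant $a$,
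$$\tau-2aj_n+a^2e=|\partial_nV+aV_t|^2+(1-a^2)\mathcal L .$$

For $\partial=\partial_t$ or $\partial_r$ we have
$$\partial\zeta=(1+a^2)\partial\bar e-2a\,\partial\bar j_n,\qquad
\partial^2\zeta=(1+a^2)\partial^2\bar e-2a\,\partial^2\bar j_n-\frac{2(\partial\bar j_n-a\,\partial\bar e)^2}{\bar e}.$$
Since $|\partial\Phi|^2\lesssim R^{-4}\Phi$, Cauchy–Schwarz gives $|\partial\bar e|^2+|\partial\bar j_n|^2\lesssim ER^{-3}\bar e$. Therefore $|\partial^i\zeta|\lesssim ER^{-1-i}$ for $i=0,1,2$.

Insert (7.5) into (7.8), and integrate the first term by parts twice. Since $\|V(t)\|_{L^2}^2\lesssim E$, that term contributes $O(E^2|J|R^{-3}+E^2R^{-2})$, including the boundary terms. By (7.6) and (7.7),
$$\int_{J^\circ}\int\zeta\ \overline{|V|^{p+1}}\,dr\,dt\lesssim E^2(1+|J|R^{-3}).$$

Now $\zeta\ge\bar e-|\bar j_n|\ge\overline{e-|j_n|}$. Also, for $t',t''\in J_i$ and $|x-y|\le50R$,
$$\int_{J_i}\int\Phi(t-t',r-x\cdot n)\,\Phi(t-t'',r-y\cdot n)\,dr\,dt\gtrsim R^{-2}.$$
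This proves the lemma with $e-|j\cdot n|$ in place of $e$. Finally, average over $n\in S^2$. The average of $e-|j\cdot n|$ is $e-|j|/2\ge e/2$. ∎

### 7.2. Sublinear growth

**Lemma 7.2.** For every interval $J\subset[0,T']$,
$$\int_J\int|U|^{p+1}\lesssim E^{3/2}\max\{|J|,E^3\}^{1/2}.$$

*Proof.* Take $R=(\max\{|J|,E^3\}/E)^{1/2}\ge E$. By (7.1), a time interval of length $O(R)$ contributes $O(ER)$. So we may assume $|J|\ge10R$, and we need only consider a maximal family of consecutive intervals $J_i$ as in Lemma 7.1.

Tile $\mathbb R^3$ by cubes $Q$ of side $R$ and center $x_Q$. Fix a small $\varepsilon_0=\varepsilon_0(p)>0$. Call the box $J_i\times Q$ *heavy* if
$$\int_{B(x_Q,20R)}e(t,x)\,dx\ge\varepsilon_0\qquad\text{for all }t\in J_i .$$
By Lemma 7.1 and (7.1), the heavy boxes contribute $O(E^2R+E^2|J|R^{-2})$ in total.

Suppose that $J_i\times Q$ is not heavy, and choose $t_*\in J_i$ at which the inequality fails. Multiply $\vec U(t_*)$ by a cutoff that equals one on $B(x_Q,10R)$ and is supported in $B(x_Q,20R)$. By (7.1), the resulting data have $\mathcal H^{s_c}$ norm at most $C_p\varepsilon_0^{1/2}+O(N^{s_c-1})$.

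By (S1), the solution with these data stays small in $\mathcal H^{s_c}$. By finite speed of propagation, it equals $U$ on $J_i\times B(x_Q,9R)$.

Let $t_i$ be the left endpoint of $J_i$. Let $\chi_Q$ be a cutoff that equals one on $B(x_Q,3R)$ and is supported in $B(x_Q,6R)$. We have just shown that $\chi_Q\vec U(t_i)$ is small in $\mathcal H^{s_c}$. A second use of (S1) and finite speed of propagation gives
$$\int_{J_i}\int_Q|U|^{p+1}\lesssim\|\chi_Q\vec U(t_i)\|_{\mathcal H^{s_c}}^2 .$$

For $|\sigma|\le1$ and $R\ge1$ we have $\sum_Q\|\chi_Qh\|_{H^\sigma}^2\lesssim\|h\|_{H^\sigma}^2$. This is direct for $\sigma=\pm1$, and the other cases follow by interpolation. So for each $i$, the boxes that are not heavy contribute $O(E)$.

The total is $O(E^2R+E^2|J|R^{-2}+E|J|R^{-1})$. With our choice of $R$, this is the stated bound. ∎

### 7.3. A time at which the past is negligible

Let $U_{\rm lin}$ be the free solution with data $\vec U(0)$. Put
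$$T_0=\lambda^2E^5N^{2\delta},\qquad S_0=\lambda E^{1/2}T_0^{-1/2}=E^{-2}N^{-\delta}.$$

**Lemma 7.3.** Every interval $J\subset[0,T']$ of length $T_0$ contains a time $t_0$ such that the free solution
$$z(t)=-\int_0^{t_0}\frac{\sin((t-t')\langle\nabla\rangle)}{\langle\nabla\rangle}f(U(t'))\,dt'$$
satisfies $\|z\|_{Y([t_0,\infty))}\lessapprox N^{-\delta/4}+N^{s_c-1}$.

*Proof.* By (7.2) and Lemma 7.2, the integral of $S$ over an interval of length $r\ge T_0$ is $\lessapprox S_0(rT_0)^{1/2}$. We claim that some $t_0\in J$ satisfies
$$\int_{t_0-r}^{t_0}S\lessapprox S_0\,r\,\langle r/T_0\rangle^{-1/2}\qquad\text{for all }r>0.\tag{7.9}$$
For $r\ge T_0$ this holds for every $t_0$. For $r\le T_0$, apply the weak $(1,1)$ maximal inequality to the restriction of $S$ to $J\cup(J-T_0)$.

We have $\vec z(t_0)=\vec U(t_0)-\vec U_{\rm lin}(t_0)$. Also $(N')^{1-s}=E^{1/2}$ and $E^{1/2}(N')^{s_c-1}=N^{s_c-1}$. So (7.1) gives
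$$\Big\|\sum_{M>N'/2}\vec z_M(t_0)\Big\|_{\mathcal H^{s_c}}\lesssim N^{s_c-1},\qquad\|z_M\|_{L^\infty_tL^2_x}\lesssim\frac{E^{1/2}}M\quad(M\le N'/2).$$
By (S1), the first part is acceptable.

Now let $M\le N'/2$. We claim that
$$\|P_Mf(U(t))\|_{L^1_x}\lesssim M^{-1}E^{1/2}S(t)^{1/2}.$$
For $M=1$ this is Cauchy–Schwarz. For $M\ge2$, the kernel of $P_M$ has mean zero. The claim then follows from Cauchy–Schwarz and the bound
$$\|U(\cdot+y)-U\|_{L^2_x}\lesssim E^{1/2}(|y|+1/N'),$$
which is a consequence of (7.1).

The dispersive bound (3.2) with $m=1$ also holds for the lowest frequency piece, where it is the standard $\langle t\rangle^{-3/2}$ estimate. Put $h_M(t)=M\langle Mt\rangle^{-1}\langle t/M\rangle^{-1/2}$. For $t\ge0$ we get
$$\|z_M(t_0+t)\|_{L^\infty_x}\lesssim E^{1/2}\int_0^\infty h_M(t+r)\,S(t_0-r)^{1/2}\,dr .$$
By (7.9) and Cauchy–Schwarz,
$$\int_0^rS(t_0-r')^{1/2}\,dr'\lessapprox S_0^{1/2}\int_0^r\langle r'/T_0\rangle^{-1/4}dr' .$$
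Since $h_M$ is decreasing, it follows that
$$\|z_M(t_0+t)\|_{L^\infty_x}\lessapprox(ES_0)^{1/2}\int_0^\infty h_M(t+r)\langle r/T_0\rangle^{-1/4}dr\lessapprox(ES_0)^{1/2}\langle t/M\rangle^{-1/2}\langle t/T_0\rangle^{-1/4}.$$
So on $[t_0,\infty)$ we have $\|z_M\|_\infty\lessapprox(ES_0)^{1/2}$ and $\|z_M\|_{L^2_tL^\infty_x}\lessapprox(MES_0)^{1/2}$.

The exponents of $Y$ satisfy $\frac2{q_1}+\frac2{r_1}=\frac3p\le1$, $\frac1{q_1}\le\frac2{r_1}$ and $r_1\ge4$. Interpolating these two bounds with the $L^\infty_tL^2_x$ bound gives
$$\|z_M\|_Y\lessapprox(ES_0)^{\frac12-\frac1{r_1}}E^{\frac1{r_1}}M^{\frac1{q_1}-\frac2{r_1}}\le N^{-\delta/4}.$$
There are only $O(\log N)$ such values of $M$, so the lemma follows. ∎

### 7.4. Closing the bootstrap

Fix a small $\eta=\eta(p)>0$. By (S1), we can split $[0,T']$ into $O(1)$ intervals $[t_1,t_2]$ on each of which $\|U_{\rm lin}\|_Y\le\eta$. We claim that each of them satisfies
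$$\int_{t_1}^{t_2}\int|U|^{p+1}\lesssim E^{3/2}T_0^{1/2}=\lambda E^4N^\delta .$$

If $t_2-t_1\le T_0$, this follows from Lemma 7.2. Otherwise, choose $t_0\in[t_1,t_1+T_0]$ by Lemma 7.3. Lemma 7.2 handles $[t_1,t_0]$.

The free evolution of $\vec U(t_0)$ is $U_{\rm lin}+z$. For large $N$, its $Y$ norm on $[t_0,t_2]$ is at most $2\eta$. By (S1) and a continuity argument, $\|U\|_{Y([t_0,t_2])}\le3\eta$. Then (S1) and (7.1) give
$$\int_{t_0}^{t_2}\int|U|^{p+1}\lesssim E^{(p+1)/2}\le E^3 .$$
This proves the claim.

Summing over the intervals and rescaling, we obtain
$$\Pi(I)=\frac\lambda E\int_0^{T'}\int|U|^{p+1}\lesssim\lambda^2E^3N^\delta=\lambda^\beta N^\delta\le N^{2k-\frac12-3\delta},$$
where the last step is (4.1). This improves (B3) for some $N=N(A,s,p)$ that is independent of $T$.

Hence (B1)–(B3) hold on $[0,\lambda T]$ for every $T$. By (5.6),
$$\|U\|_{L^q([0,\infty)\times\mathbb R^3)}\le C(A,s,p).$$
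This is the Goal of Section 2, and Theorem 1 follows. ∎
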